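\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\DD}{{\cal D}}
\newcommand{\DT}{\widetilde{\cal D}}
\newcommand{\CC}{{\cal C}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fract}{Fract}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ker}{Ker}
\newcommand{\st}[1]{\par\medskip\noindent{\bf #1.}}
\newcommand{\pf}{\par\noindent{\bf Proof.} }
\begin{document}
\title{Stratification of prime spectrum without solvability or torus action}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Introduction.}
The prime spectrum of a Noetherian algebra obtained by quantization is expected to resemble the orbit space of an algebraic group. It should split into finitely many locally closed pieces governed by commutative algebras. Its primitive ideals should coincide both with the locally closed points and with the rational ideals. The last property is called the Dixmier--Moeglin equivalence.

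The equivalence was proved for enveloping algebras in [D], [M], [IS]. Goodearl [G] asked for a general theory explaining the similar behaviour of quantum algebras. Panov [P2] proposed a system of axioms for quantum solvable algebras and stratified their spectra. Other stratifications are due to Goodearl--Letzter [GL] and Cauchon [C]. Later work treats actions of algebraic groups [Lo], cocommutative Hopf algebras [BL] and many particular families; see the survey [B]. These results rest on a special structure: the structure theory of Lie algebras, a chain of Ore extensions, or a group action with finitely many stable primes. Some hypothesis is needed, since the equivalence fails for certain Noetherian algebras of finite Gelfand--Kirillov dimension [BLLM].

In this paper we prove a stratification theorem which uses none of these structures. From [P1], [P2] we keep one notion, that of an element of finite adjoint action. Call such an element \emph{of rank one} if its adjoint action is nilpotent, or diagonalizable with integer eigenvalues, or diagonalizable with eigenvalues the powers of a single $q$ which is not a root of unity (Definition 1.2 adds a fourth type). Suppose that, over a field of characteristic zero, $R$ has finite Gelfand--Kirillov dimension, $R\otimes R^{\op}$ is Noetherian, and $R$ is spanned by the ordered monomials in finitely many elements of rank one. We prove the following.

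\medskip
\emph{$\Spec R$ is a finite union of locally closed strata, each mapping continuously to the spectrum of an affine commutative domain with finite fibres of bounded size (Theorem 3.3). Every rational ideal of $R$ is locally closed. Over an uncountable field the Dixmier--Moeglin equivalence holds, and the primitive ideals are exactly the primes lying over closed points (Corollary 3.4).}
\medskip

The actual hypothesis is weaker: $R$ has to be spanned by \emph{flows} (Definition 1.1). One proof thus applies to enveloping algebras of algebraic Lie algebras, one-parameter quantum matrices and quantum Weyl algebras, $U_q(\g)$ and its parabolic subalgebras, acyclic quantum cluster algebras, skein algebras of surfaces, and Cherednik algebras. Parts of the conclusion are known for several of these families. We list them to show the range of the criterion. The result is sharp in three respects: ``finite fibres'' cannot be replaced by ``injective'', ``spanned'' cannot be replaced by ``generated'', and rank one cannot be replaced by rank two (Examples 3.7--3.9). We do not describe the inclusions between primes of different strata.

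The proof attaches to each factor of $R$ a module of twisted traces over an algebra of differential and $q$-difference operators. A count of dimensions shows that this module is holonomic away from a proper closed subset of the spectrum (Proposition 2.6). Each prime in a fibre contributes to its multiplicity (Lemma 2.9), so Bernstein's inequality bounds the fibre. Holonomic systems for traces go back to Harish-Chandra and Hotta--Kashiwara [HK]. They were used for Poisson varieties with finitely many symplectic leaves by Etingof--Schedler [ES], and Losev's appendix to that paper treats prime ideals in the same setting. Our count imitates Kleiman's theorem on generic translates, but it needs no semiclassical limit.

\section{Basic definitions and examples}

Throughout, $F$ is a field of characteristic zero and $R$ is a finitely generated $F$-algebra. Noetherian means left and right Noetherian. The letter $q$ denotes an element of $F^*$ which is not a root of unity; it may differ from one flow or element to another. If $R$ is Noetherian and $Q$ is a prime ideal, $Z(Q)$ denotes the center of the Goldie quotient ring $\Fract(R/Q)$. The ideal $Q$ is \emph{rational} if the field $Z(Q)$ is algebraic over $F$.

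\st{Definition 1.1} A series $\Phi\in R[[z]]$ is a \emph{flow} if it is of one of the following kinds.\\
1) \emph{Polynomial}: $\Phi\in R[z]$.\\
2) \emph{Differential}: there is a nonzero $d\in F[z]$ such that $d\,\Phi'\in R[z]\Phi$ and, for each $y\in R$, $d^m\Phi y\in R[z]\Phi$ for some $m\ge0$.\\
3) \emph{$q$-difference}: $\Phi(qz)\in R[z]\Phi(z)$ and, for each $y\in R$, $\Phi(z)y\in R[z]\Phi(q^{-m}z)$ for some $m\ge 0$.

In 2) and 3) the elements $y$ with the required property form a subalgebra, so it is enough to check generators. We impose three conditions on $R$.

\st{Condition A1} The algebra $R\otimes_FR^{\op}$ is Noetherian. (Then $R$ is Noetherian too.)

\st{Condition A2} The Gelfand--Kirillov dimension of $R$ is finite.

\st{Condition A3} There are flows $\Phi_1,\ldots,\Phi_n$ such that $R$ is spanned over $F$ by the coefficients of the series
$$\Psi(z)=\Phi_1(z_1)\Phi_2(z_2)\cdots\Phi_n(z_n).$$

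Most flows come from elements of finite adjoint action. Let $l_x$ and $r_x$ be the operators of left and right multiplication by $x$.

\st{Definition 1.2} An element $x\in R$ is \emph{of rank one} if, for one of the four sequences of polynomials
$$\begin{array}{ll}
\text{(a)}& f_m(u,v)=(u-v)^m,\\[2pt]
\text{(b)}& f_m(u,v)=\prod_{|j|\le m}(u-v-j),\\[2pt]
\text{(c)}& f_m(u,v)=\prod_{|j|\le m}(u-q^jv),\\[2pt]
\text{(d)}& f_m(u,v)=(u-v)\prod_{j=1}^m\bigl(u^2+v^2-(q^j+q^{-j})uv+(q^j-q^{-j})^2\bigr),
\end{array}$$
every $y$ in some generating set of $R$ satisfies $f_m(l_x,r_x)y=0$ for some $m$.

For a nonzero element of a Noetherian domain, type (c) means that each $y\in R$ is a sum of eigenvectors of $\Ad_x:a\mapsto xax^{-1}$ in $\Fract(R)$, with eigenvalues in $q^{\Z}$.

\st{Lemma 1.3} If $x$ is of rank one, there is a flow whose coefficients span $F[x]$.
\pf We use the $q$-exponential (quantum dilogarithm)
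$$e_q(t)=\sum_{s\ge0}\frac{t^s}{(1-q)\cdots(1-q^s)},\qquad e_q(qt)=(1-t)e_q(t).$$
According to the type of $x$, let $\varphi(u,z)\in F[u][[z]]$ be
$$e^{zu},\qquad (1+z)^u,\qquad e_q(zu),\qquad e_q(z\xi)e_q(z\xi^{-1})\ \text{ where } u=\xi+\xi^{-1}.$$
Put $\Phi=\varphi(x,z)$. The coefficient of $z^s$ in $\varphi$ has degree exactly $s$, so the coefficients of $\Phi$ span $F[x]$. We have respectively $\Phi'=x\Phi$, $(1+z)\Phi'=x\Phi$, $\Phi(qz)=(1-zx)\Phi(z)$, and $\Phi(qz)=(1-zx+z^2)\Phi(z)$.

Suppose that $f_m(l_x,r_x)y=0$. Let $G\in F[u,v][[z]]$ be $e^{z(u-v)}$ in case (a), $(1+z)^{m+u-v}$ in case (b), and $\varphi(u,z)/\varphi(v,q^{-m}z)$ in cases (c), (d). We claim that $f_m$ divides the coefficient of $z^s$ in $G$ for $s>2m$. This is clear in case (a). In the other cases $f_m$ is squarefree, and its zeros over $\overline F$ are given, for $|j|\le m$, by
$$u=v+j;\qquad u=q^jv;\qquad u=q^j\xi+q^{-j}\xi^{-1},\ v=\xi+\xi^{-1}.$$
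At each zero $G$ is a polynomial in $z$ of degree at most $2m$, because $e_q(q^jt)/e_q(q^{-m}t)=\prod_{i=-m}^{j-1}(1-q^it)$. The claim follows, and so $G(l_x,r_x,z)y\in R[z]$. This series is $\Phi y\Phi^{-1}$, $(1+z)^m\Phi y\Phi^{-1}$ or $\Phi(z)y\Phi(q^{-m}z)^{-1}$. $\Box$

\st{Lemma 1.4} Let $R$ be generated by elements $x_1,\ldots,x_n$ of rank one. Suppose that they can be given positive integer weights so that, for all $i<j$ and some $\lambda_{ij}\in F^*$, the element $x_ix_j-\lambda_{ij}x_jx_i$ is a linear combination of words of smaller weight than $x_ix_j$. Then $R$ obeys A1--A3.
\pf For the weight filtration, the graded algebras of $R$ and of $R\otimes R^{\op}$ are factors of algebras of twisted polynomials. This gives A1, A2 and $R=F[x_1]\cdots F[x_n]$. Lemma 1.3 gives A3. $\Box$

\medskip
The following examples are not used in the proof of the main theorem.

\st{Example 1. Enveloping algebras} Let $F$ be algebraically closed and $\g$ the Lie algebra of a linear algebraic group. Then $\g$ has a basis consisting of nilpotent elements and differentials of cocharacters. These are of types (a) and (b) in $U(\g)$. Lemma 1.4 applies with all weights equal to $1$.

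\st{Example 2. Quantum solvable algebras} We use the notation of [P2], Section 1, with $C=F$. Thus $R_i=R_{i+1}[x_i;\tau_i,\delta_i]$ and $\delta_i\tau_i=q_i\tau_i\delta_i$. Assume that the $q_i$ and all commutation scalars lie in $q^\Z$, and that the $\delta_i$ are locally nilpotent. Assume also that $R$ is pure quantum, i.e.\ $\Fract(R)$ contains no Weyl algebra.

Let $E$ be the subalgebra of $\Fract(R)$ spanned by the generalized eigenvectors of $\Ad_{x_i}$ with eigenvalues in $q^\Z$. If $y\in R_{i+1}$ and $\tau_i(y)=\lambda y$, then $(\Ad_{x_i}-\lambda)y=\delta_i(y)x_i^{-1}$, and $\delta_i(y)$ is zero or again a $\tau_i$-eigenvector. Hence $R_i\subset E$. The defining relations then give $x_j\in E$ for $j=i-1,\ldots,1$ in turn. By [P1], Proposition 3.4, $\Ad_{x_i}$ has no nontrivial Jordan blocks. So $x_i$ is of type (c), and Lemma 1.4 applies with rapidly decreasing weights. This covers the one-parameter quantum matrices and quantum Weyl algebras, and $U_q^+$.

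\st{Example 3. The algebra $U_q(\g)$} Let $\g$ be semisimple, and let $E_i^\pm,K_i^{\pm1}$ be the usual generators. For $x=E_i^+$ the Serre relations and the formula for $[E_i^+,E_j^-]$ give
$$\prod_{s=0}^{-a_{ij}}(l_x-q_i^{-a_{ij}-2s}r_x)E_j^+=0\quad(j\ne i),\qquad
\prod_{s=-1}^{1}(l_x-q_i^{2s}r_x)E_j^-=0 .$$
Thus $E_i^+$ is of type (c), and so are $E_i^-$ and $K_i^{\pm1}$. The root vectors are images of the $E_i^\pm$ under Lusztig's automorphisms, hence are of type (c) too. By [DK], Proposition 1.7, they commute up to powers of $q$ and terms which are lower in a lexicographic order. Only finitely many inequalities occur, so they can be realized by integer weights, and Lemma 1.4 applies. It also applies to any subalgebra spanned by the ordered monomials in some of these generators, for instance to the parabolic subalgebras.

\st{Example 4. Acyclic quantum cluster algebras} A quantum cluster algebra lies in the quantum torus of each of its seeds [BZ], so every cluster variable is of type (c). For an acyclic seed the algebra is generated by the variables $X_i$ of the seed, their mutations $X_i'$, and the inverses of the frozen variables. By the relations in [BZ], Section 7, Lemma 1.4 applies if the $X_i'$ are given a large weight.

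\st{Example 5. Skein algebras} Let $R$ be the Kauffman bracket skein algebra of an oriented surface of finite type, with parameter $A$ and $q=A^2$. Conditions A1--A3 pass to factor algebras, so we may add punctures and choose an ideal triangulation. By [AF], Section 3, finitely many simple closed curves generate $R$ and satisfy the weight condition of Lemma 1.4.

A simple closed curve $x$ is of type (d). Indeed, take a simple diagram which meets $x$ in $j\ge1$ points, and let $\tau$ be the twist along $x$ by $1/j$ of a turn. Modulo diagrams meeting $x$ in fewer points, the skein relation gives $l_x=A^j\tau+A^{-j}\tau^{-1}$ and $r_x=A^{-j}\tau+A^j\tau^{-1}$. Taking $\xi=A^{-j}\tau$, we see that the $j$-th quadratic factor in (d) lowers the number of intersections. Diagrams disjoint from $x$ are killed by $l_x-r_x$.

\st{Example 6. Cherednik algebras} A rational Cherednik algebra has graded algebra $F[\mathfrak h\oplus\mathfrak h^*]\rtimes W$, which gives A1 and A2. The invariant polynomials on $\mathfrak h$ and on $\mathfrak h^*$ are of type (a). Together with polynomial flows they give A3.

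For a double affine Hecke algebra $R$ we need flows which do not come from Lemma 1.3. We use the following facts from [Ch], Chapter 3, writing $q$ for the fractional power of the parameter which occurs in the relations. One has $R=F[X]\,{\cal H}\,F[Y]$, where $\cal H$ is the finite Hecke algebra. The elements $X^\mu T_w$, with $w$ in the extended affine Weyl group $\widehat W$, form a basis. There is an embedding $R\subset F(X)\rtimes\widehat W$, where $w(X^\mu)\in q^{\Z}X^{\bar w\mu}$ and $\bar w\in W$. Finally, a duality anti-isomorphism exchanges $X$ and $Y$.

For a fundamental weight $\lambda$ put $\Phi_\lambda(z)=\prod_{\mu\in W\lambda}e_q(zX^\mu)$. For $y\in R$ and large $m$, the series $\Phi_\lambda(z)y\Phi_\lambda(q^{-m}z)^{-1}\in R[[z]]$ is a polynomial, as one sees in $F(X)\rtimes\widehat W$. So $\Phi_\lambda$ is a flow. Its coefficient of $z^s$ is $W$-invariant with leading weight $s\lambda$. Hence products of these coefficients, one for each $\lambda$, span $F[X]^W$. Compose the duality with the anti-automorphism $fw\mapsto w^{-1}f$ of the skew group ring; the same argument then applies to $F[Y]^W$. Since $F[X]$ and $F[Y]$ are finite over their invariants, A3 holds.

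A product of $k$ generators involves only $X^\mu T_w$ with $|\mu|$ and the length of $w$ of order $O(k)$, which gives A2. For A1, filter $R$ by the length of $w$. The length of $t_\lambda v$, $v\in W$, is $\sum_{\alpha>0}|\langle\lambda,\alpha\rangle-\epsilon_\alpha(v)|$ with $\epsilon_\alpha(v)\in\{0,1\}$. Therefore the graded algebra is a finite module, on each side, over the subalgebra generated by $F[X]$ and the $T_{t_\lambda}$, where $\lambda$ runs over the primitive lattice vectors on the edges of the Weyl chambers. These generators commute up to scalars, and A1 follows.

\section{Twisted traces are generically holonomic}

In this section we construct the module of twisted traces. We show that it has a holonomic part (Proposition 2.6), and that this part bounds a number of prime ideals (Proposition 2.10). We begin with three lemmas on operators.

Consider variables $z=(z_1,\ldots,z_n)$, each declared to be either differential or $q_i$-difference. Let $\DD$ be the $F$-algebra generated by $z_i$ and $\partial_i=\partial/\partial z_i$ for the differential variables, and by $z_i^{\pm1}$ and $\sigma_i^{\pm1}$ for the others, where $\sigma_i$ is the substitution $z_i\mapsto q_iz_i$. Let $\DD_k$ be the span of the products of at most $k$ generators. For a vector space $M$, the algebra $\DD$ acts on $M((z))=M[[z]][z_1^{-1},\ldots,z_n^{-1}]$. If $K\supset F$ is a field and $U$ is an element or a finite subset of a $K\otimes\DD$-module, we put
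$$h_U(k)=\dim_KK\DD_kU .$$

The first lemma is Bernstein's inequality, with Joseph's proof (see [KL], Chapter 8).

\st{Lemma 2.1} There is $\varepsilon>0$, depending only on $n$, such that $h_\xi(k)\ge\varepsilon k^n$ for every nonzero $\xi$ and all $k$.
\pf Let $0\ne D\in K\DD_k$. We remove the variables from $D$ one at a time. For a differential variable, at most $k$ commutators with $z_i$ and $\partial_i$ give a nonzero operator free of $z_i,\partial_i$. For a difference variable, conjugation by $\sigma_i$ and by $z_i$ multiplies $z_i^a\sigma_i^b$ by $q_i^a$ and $q_i^{-b}$. Interpolation polynomials of degree $2k$ in these two conjugations extract a nonzero component with fixed $(a,b)$, which we multiply by $\sigma_i^{-b}z_i^{-a}$. Neither operation raises the degree in the other variables. Hence $1$ lies in the $K$-span of $\DD_{ck}D\DD_{ck}$, where $c=6n$.

It follows that $D$ does not kill $\DD_{ck}\xi$. So $K\DD_k$ embeds in the space of linear maps $K\DD_{ck}\xi\to K\DD_{(c+1)k}\xi$, and $h_\xi((c+1)k)^2\ge\binom{k+2n}{2n}$. $\Box$

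\medskip
The next lemma is Macaulay's argument with standard monomials. It shows that holonomicity can be recognized from a single value of $h_\xi$.

\st{Lemma 2.2} Suppose that $h_\xi(k_0)<\binom{k_0+n+1}{n+1}$ for some $k_0\ge1$. Then $h_\xi(k)\le e(k+1)^n$ for all $k$, where $e$ depends only on $n$ and $k_0$.
\pf Let $y_1,\ldots,y_m$, $2n\le m\le4n$, be the generators of $\DD$. We have $y_iy_j\in F^*y_jy_i+F$, so the ordered monomials $y^a$ with $|a|\le k$ span $\DD_k$. Order $\N^m$ by degree and then lexicographically. Call $a$ standard if $y^a\xi$ is not a linear combination of the $y^b\xi$ with $b<a$. Then $h_\xi(k)$ is the number of standard $a$ with $|a|\le k$. Multiplying a relation by $y_i$, we see that increasing a coordinate of a nonstandard $a$ leaves it nonstandard.

Suppose that a standard $a$ has $n+1$ coordinates which are at least $k_0$. Then every $b$ with $|b|\le k_0$ supported on these coordinates is standard, contrary to the hypothesis. Hence $h_\xi(k)\le\binom mn k_0^{m-n}(k+1)^n$. $\Box$

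\medskip
Let $\DD'$ be a copy of $\DD$ in new variables $z'$. Then $\DT=\DD'\otimes\DD$ is an algebra of the same kind in $2n$ variables. We write $\tilde h$ for its growth functions. If $M$ is a $K\otimes\DD$-module, then $M((z'))$ is a $K\otimes\DT$-module.

\st{Lemma 2.3} Let $\eta\in M[[z']]$ satisfy $\tilde h_\eta(k)\le e(k+1)^{2n}$ for all $k$. Then every finite set $U$ in the $K$-span of the coefficients of $\eta$ satisfies
$$\limsup_{k\to\infty}h_U(k)/k^n\le4^n\,n!\,e .$$
\pf The operators $\partial'_i$ and $(z'_i)^{-1}(\sigma'_i-1)$ preserve $M[[z']]$. Up to a nonzero scalar, each coefficient of $\eta$ is the constant term of $D\eta$ for a product $D$ of these operators. So there is a constant $c$, depending on $U$, such that each element of $K\DD_kU$ is the constant term of a series in $M[[z']]\cap K\DT_{k+c}\eta$.

Choose $h_U(k)$ such series with linearly independent constant terms, and multiply them by all monomials in $z'$ of degree at most $k$. Comparison of lowest terms shows that the products are linearly independent. Therefore
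$$\binom{k+n}{n}h_U(k)\le\tilde h_\eta(2k+c)\le e(2k+c+1)^{2n}.\qquad\Box$$

From now on $R$ obeys A1--A3. We declare $z_i$ to be a $q_i$-difference variable if $\Phi_i$ is a $q_i$-difference flow, and a differential variable otherwise. Put
$$\Theta=\Psi(z')\Psi(z).$$

Let $L$ be a finitely generated field extension of $F$, and $B$ a factor algebra of $L\otimes R$. We keep the letters $\Psi,\Theta$ for the images of these series over $B$. The algebra $\Lambda=\Lambda(B)=B\otimes_LB^{\op}$ is Noetherian by A1. It acts on $B$ from the left and from the right:
$$(a\otimes b)x=axb,\qquad x(a\otimes b)=bxa .$$
It acts on series coefficientwise, and this action commutes with the operators. Take a third set of variables $w=(w_1,\ldots,w_n)$ and put $K=L(w)$. Define
$$J=\{\rho\in\Lambda[w]:\ \Psi(w)\rho=0\},\qquad N=\Lambda\DD\Psi\subset B((z)),\qquad \widetilde N=\Lambda\DT\Theta\subset B((z',z)).$$
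Here $J$ is a right ideal of $\Lambda[w]$, and $N,\widetilde N$ are left $\Lambda$-modules.

\st{Definition 2.4} The \emph{modules of twisted traces} of $B$ are
$$M(B)=(K\otimes_LN)/J(K\otimes_LN),\qquad \widetilde M(B)=(K\otimes_L\widetilde N)/J(K\otimes_L\widetilde N).$$
They are modules over $K\otimes\DD$ and $K\otimes\DT$ respectively. Square brackets denote classes in them. An element $T\in\Lambda$ is called \emph{$k$-small} if
$$\tilde h_{[T\Theta]}(k)<\binom{k+2n+1}{2n+1}.$$

One may think of $[a\Psi]$ as the trace of $a\Psi(z)\Psi(w)$. A surjection $B\to B'$ of factor algebras of $L\otimes R$ induces a homomorphism $M(B)\to M(B')$. Expansion in $z'$ embeds $\widetilde N$ in $N((z'))$ and induces a homomorphism of $K\otimes\DT$-modules
$$\widetilde M(B)\longrightarrow M(B)((z')).\eqno(2.1)$$

Fix a finite dimensional generating subspace $V\ni1$ of $R$. Let $B_k$ be the $L$-span of the image of $V^k$ in $B$. Put $\gamma(k)=\dim_LB_k$ and $\Lambda_k=B_k\otimes_LB_k$, so that $\dim_L\Lambda_k=\gamma(k)^2$.

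\st{Lemma 2.5} There is an integer $c\ge2$ such that for all $k\ge1$:\\
1) $\dim_L\Lambda_k\DT_k\Theta\le(ck+1)^{2n}\gamma(ck)$;\\
2) the $L[w]$-module $\Psi(w)\Lambda_k[w]$ has rank at most $\gamma(ck)$.
\pf First take one flow $\Phi$ in one variable $z$. Put $W_j=\sum_{i=0}^{j}z^iV^j$. We claim that, for a suitable $c$ and all $k\ge 1$, there are $g_k\in F(z)^*$ and $\Phi^{[k]}\in R[[z]]$ with
$$(\DD_k\Phi)V^k\subset g_kW_{ck}\Phi^{[k]}.\eqno(2.2)$$

For a polynomial flow take $g_k=1$ and $\Phi^{[k]}=1$.

For a differential flow, replace $d$ by a power and choose $b\ge1$ so that $d\in W_b$, $d\Phi'\in W_b\Phi$ and $d\Phi V\subset W_b\Phi$. Induction gives $\partial^j\Phi\in d^{-j}W_{bj}\Phi$ and $\Phi V^k\subset d^{-k}W_{bk}\Phi$. So the left side of (2.2) lies in $d^{-2k}W_{3bk}\Phi$.

For a $q$-difference flow choose $m$ and $b$ so that $\sigma\Phi\in W_b\Phi$ and $\Phi V\subset W_b\,\sigma^{-m}\Phi$. For $|j|\le k$ we get
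$$(\sigma^j\Phi)V^k\subset W_{bk}\,\sigma^{j-mk}\Phi\subset W_{3bk}\,\sigma^{-k-mk}\Phi .$$
So the left side of (2.2) lies in $z^{-k}W_{(3b+2)k}\,\sigma^{-k-mk}\Phi$.

Now let $\Xi$ be $\Psi$ or $\Theta$. Apply (2.2) to its factors from right to left, with $k,ck,c^2k,\ldots$ in place of $k$. After enlarging $c$ we obtain a series $\Xi^{[k]}$ and a nonzero product $g_k$ of rational functions of single variables with the following property. For every operator $D$ of degree at most $k$, the space $V^k(D\Xi)V^k$ lies in the span of the series $g_k\,f\,a\,\Xi^{[k]}$, where $a\in V^{ck}$ and $f$ is a monomial of degree at most $ck$ in each variable. Both statements follow by passing to $B$. $\Box$

\medskip
The next statement is the main step of the paper.

\st{Proposition 2.6} If $B\ne0$, then for some $k\ge1$ there is a nonzero $k$-small element $T\in\Lambda$.
\pf Fix $k\ge1$ and suppose that no nonzero element of $\Lambda_k$ is $k$-small. Put
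$$\mu=\binom{k+2n+1}{2n+1},\qquad Y=\Lambda_k\DT_k\Theta .$$
By Lemma 2.5, 2) we can choose $\rho_1,\ldots,\rho_s\in J\cap\Lambda_k[w]$, linearly independent over $K$, with $s\ge\gamma(k)^2-\gamma(ck)$. For $p\in L^n$ let $J(p)\subset\Lambda_k$ be the $L$-span of the values $\rho_j(p)$, and put $Y(p)=J(p)\DT_k\Theta\subset Y$.

Let $0\ne T\in\Lambda_k$. The subspace $\sum_jK\rho_j\DT_k\Theta$ of $K\otimes_LY$ maps to zero in $\widetilde M(B)$. So, modulo this subspace, $KT\DT_k\Theta$ has dimension at least $\mu$. A matrix over $L[w]$ keeps its rank on a nonempty Zariski-open subset of $L^n$, and $L$ is infinite. Hence there is a point $p=p(T)$ such that

\smallskip
(i) $J(p)$ has codimension at most $\gamma(ck)$ in $\Lambda_k$;

(ii) the image of $LT\DT_k\Theta$ in $Y/Y(p)$ has dimension at least $\mu$.
\smallskip

Let $r$ be the least integer with $r\ge\gamma(k)^2/\gamma(ck)$. For $i=1,\ldots,r$ choose in turn
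$$0\ne T_i\in\Lambda_k\cap J(p_1)\cap\cdots\cap J(p_{i-1}),\qquad p_i=p(T_i).$$
This is possible by (i), because $(i-1)\gamma(ck)<\gamma(k)^2$. Put $Y_0=Y$ and $Y_i=Y_{i-1}\cap Y(p_i)$. By the choice of $T_i$ we have $T_i\DT_k\Theta\subset Y_{i-1}$. So (ii) gives $\dim Y_{i-1}/Y_i\ge\mu$, and therefore $r\mu\le\dim Y$. By Lemma 2.5, 1) we obtain
$$\binom{k+2n+1}{2n+1}\le(ck+1)^{2n}\left(\frac{\gamma(ck)}{\gamma(k)}\right)^2.$$

If this holds for all $k$, then $\gamma(ck)/\gamma(k)\to\infty$. Then $\gamma(c^j)$ grows faster than any exponential function of $j$. This contradicts A2, by which $\gamma$ is bounded by a polynomial. $\Box$

\st{Definition 2.7} Let $Q$ be a prime ideal of $R$ and $\iota:Z(Q)\to L$ an embedding over $F$. The \emph{$L$-point} attached to $(Q,\iota)$ is the image $B$ of $L\otimes R$ in
$$S=L\otimes_{Z(Q)}\Fract(R/Q),$$
regarded as a factor algebra of $L\otimes R$.

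The kernel of $L\otimes R\to B$ determines the pair $(Q,\iota)$. Indeed, it meets $R$ in $Q$. If $h=ac^{-1}\in Z(Q)$, then $\iota(h)$ is the only $\lambda\in L$ for which $1\otimes a-\lambda\otimes c$ vanishes in $B$.

Denote by $\CC$ the set of regular elements of $R/Q$. Statement 2) below is a case of Martindale's theorem [Ma].

\st{Lemma 2.8} Let $B$ be an $L$-point. Then\\
1) every nonzero ideal of $B$ meets $\CC$, so $B$ is prime;\\
2) both actions of $\Lambda$ on $B$ are faithful;\\
3) $\Lambda$ is prime.
\pf 1) The ring $S$ is simple with center $L$. It is Noetherian because $L$ is finitely generated, and $S=\CC^{-1}B$. Let $U\ne0$ be a left ideal of $S$ with $UB\subset U$. For $c\in\CC$ the chain $U\subset Uc^{-1}\subset Uc^{-2}\subset\cdots$ stabilizes, so $Uc^{-1}=U$. Thus $U$ is two-sided, and $U=S$. For a nonzero ideal $I$ of $B$ this gives $\CC^{-1}I=S$.

2) We have just shown that $S$ is a simple $S\otimes_LB^{\op}$-module. Its endomorphism ring is the centralizer of $B$ in $S$, which is $L$. Suppose that $\sum_ia_ixb_i=0$ for all $x\in B$, where the $a_i$ are linearly independent over $L$. By the density theorem there are $u_j\in S$ and $v_j\in B$ with $\sum_ju_ja_iv_j=\delta_{i1}$. Then $b_1=\sum_ju_j\sum_ia_iv_jb_i=0$. In the same way all $b_i=0$. The right action differs from the left one by the flip of tensor factors.

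3) Let $\mathfrak a,\mathfrak b$ be ideals of $\Lambda$ with $\mathfrak{ab}=0$ and $\mathfrak b\ne0$. Then $\mathfrak bB$ is a nonzero ideal of $B$, so it contains some $c\in\CC$. Hence $\mathfrak a(c\otimes1)$ kills $B$ and is zero. Since $c\otimes1$ is regular in $\Lambda$, we get $\mathfrak a=0$. $\Box$

\st{Lemma 2.9} If $B$ is an $L$-point and $0\ne T\in\Lambda$, then $[T\Psi]\ne0$ in $M(B)$.
\pf The coefficients of $\Psi$ span $B$. By Lemma 2.8, 2) the module $\Lambda\Psi$ is free of rank one, and $J\cap\Lambda=0$.

Suppose that $[T\Psi]=0$. Clearing denominators, we get an equality
$$g\,T\Psi=\sum_j\rho_j\nu_j,\qquad 0\ne g\in L[w],\quad\rho_j\in J,\quad\nu_j\in N .$$
Let $N_0$ be the $\Lambda$-module generated by $\Psi$ and the finitely many $\nu_j$. The ring $\Lambda$ is prime Noetherian, so $\Fract(\Lambda)$ is simple Artinian and flat over $\Lambda$. The free module $\Fract(\Lambda)\Psi$ is therefore a direct summand of $\Fract(\Lambda)\otimes_\Lambda N_0$. This gives a $\Lambda$-linear map $N_0\to\Fract(\Lambda)$ sending $\Psi$ to $1$. Multiply it on the right by a common right denominator $s$ of the images of the $\nu_j$. We obtain a $\Lambda$-linear map $\phi:N_0\to\Lambda$ with $\phi(\Psi)=s$ regular.

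Extend $\phi$ by linearity over $L[w]$. Then $gTs=\sum_j\rho_j\phi(\nu_j)\in J$. Since $B[[w]]$ is torsionfree over $L[w]$, we get $Ts\in J\cap\Lambda=0$. Hence $T=0$, a contradiction. $\Box$

\st{Proposition 2.10} For every $k_0\ge1$ there is a number $\ell$, depending only on $n$ and $k_0$, with the following property. Let $B$ be any factor algebra of $L\otimes R$ and let $T\in\Lambda(B)$ be $k_0$-small. Then there are at most $\ell$ $L$-points $B'$ which are factors of $B$ and for which $T$ has nonzero image in $\Lambda(B')$.
\pf Lemma 2.2, applied to $\DT$, gives $\tilde h_{[T\Theta]}(k)\le e(k+1)^{2n}$ with $e=e(n,k_0)$. The same bound holds for the image $\eta\in M(B)[[z']]$ of $[T\Theta]$ under (2.1). By A3, the span of the coefficients of $\eta$ contains $[T(a\Psi)]$ for every $a\in B$.

Let $B/P_1,\ldots,B/P_r$ be distinct $L$-points as in the statement. Number them so that $P_i\not\subset P_j$ for $i<j$. Since $P_j$ is prime, it does not contain $P_1\cap\cdots\cap P_{j-1}$. By Lemma 2.8, 1) there is $a_j\in P_1\cap\cdots\cap P_{j-1}$ which is regular modulo $P_j$ (take $a_1=1$). Put
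$$\xi_j=[T(a_j\Psi)]=[T(a_j\otimes1)\Psi]\in M(B),\qquad U=\{\xi_1,\ldots,\xi_r\}.$$
The image of $\xi_j$ in $M(B/P_i)$ is zero for $i<j$. Its image $\bar\xi_j$ in $M(B/P_j)$ is nonzero by Lemma 2.9.

Put $E_j=\sum_{i\ge j}K\DD_k\xi_i$. Then $E_j/E_{j+1}$ maps onto $K\DD_k\bar\xi_j$. Lemma 2.1 gives $h_U(k)\ge r\varepsilon k^n$. By Lemma 2.3, $r\le4^nn!\,e/\varepsilon$. $\Box$

\section{Stratification of spectrum}

In this section we specialize a small element along a family of prime ideals and obtain the stratification (Theorem 3.3). We then deduce the Dixmier--Moeglin equivalence (Corollary 3.4) and discuss the hypotheses (Examples 3.7--3.9). The algebra $R$ obeys A1--A3. The first two lemmas are essentially known; see [V] for the first and compare [Lo], Section 2, for the second.

\st{Lemma 3.1} For every prime ideal $P$, the field $H=Z(P)$ is finitely generated over $F$.
\pf Put $S=\Fract(R/P)$. The ring $S\otimes_FS^{\op}$ is a localization of a factor of $R\otimes R^{\op}$, hence is Noetherian. It is free over its central subring $H\otimes_FH$, so this subring is Noetherian too. An intermediate field $F\subset E\subset H$ is determined by the kernel of $H\otimes_FH\to H\otimes_EH$, and this kernel increases with $E$. So the intermediate fields satisfy the ascending chain condition. $\Box$

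\medskip
Fix a prime $P$ and put $A=R/P$. We identify the primes of $A$ with the primes of $R$ containing $P$. Let $Z=F[h_1,\ldots,h_t]$ be a subalgebra of $Z(P)$. Then
$$I_Z=\{a\in A:\ ah_i\in A\text{ for all }i\}$$
is a nonzero ideal of $A$. For each $y$ in the subring $AZ\subset\Fract(A)$ we have $I_Z^my\subset A$ for large $m$.

\st{Lemma 3.2} Let $Q$ be a prime of $A$ with $Q\not\supset I_Z$. The map $A\to A/Q$ extends to a homomorphism $f_Q:AZ\to\Fract(A/Q)$ with $f_Q(Z)\subset Z(Q)$. The map
$$\pi:Q\mapsto Z\cap\Ker f_Q\in\Spec Z$$
is continuous on the set of such primes.
\pf A bar denotes reduction modulo $Q$. Every $I_Z^m$ contains an element $c$ with $\bar c$ regular. For $h\in Z$ with $I_Z^mh\subset A$ put $h^*=\bar c^{\,-1}\,\overline{ch}$. For $x\in A$ and $a\in I_Z^m$, the identity $(ch)xa=cx(ah)$ gives $h^*\bar x\bar a=\bar x\,\overline{ah}$. Taking $x=1$ we get $\overline{ah}=h^*\bar a$. Taking then $a=c$ we see that $h^*$ commutes with all $\bar x$.

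Consequently, for every $y\in AZ$ there is a unique element $f_Q(y)$ such that $\overline{ay}=\bar af_Q(y)$ for all $a\in I_Z^m$, when $m$ is large. The map $f_Q$ is additive. It is multiplicative, because for $a\in I_Z^{2m}$ we have $ay\in I_Z^m$ and so $\overline{ayy'}=\bar af_Q(y)f_Q(y')$. Finally, $h\in\pi(Q)$ if and only if $I_Z^mh\subset Q$, where $m$ depends only on $h$. This is a closed condition on $Q$. $\Box$

\medskip
We denote by $\kappa(\p)$ the residue field of $\p\in\Spec Z$. The map $f_Q$ embeds $\kappa(\pi(Q))$ in $Z(Q)$.

\st{Theorem 3.3} Let $R$ obey Conditions A1--A3. There is a finite partition $\Spec R=X_1\sqcup\cdots\sqcup X_s$ with the following properties.\\
1) Each $X_i$ is locally closed, of the form $\{Q:\ Q\supset P_i,\ Q\not\supset I_i\}$, where $P_i$ is prime and $I_i\supsetneq P_i$ is an ideal. Each union $X_i\cup\cdots\cup X_s$ is closed.\\
2) For each $i$ there is a finitely generated subalgebra $Z_i\subset Z(P_i)$, with field of fractions $Z(P_i)$, such that the continuous map $\pi_i:X_i\to\Spec Z_i$ of Lemma 3.2 is defined on all of $X_i$. It sends $P_i$ to the generic point.\\
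3) There is a number $\ell$ such that, for all $i$ and all $\p\in\Spec Z_i$,
$$\sum_{Q\in\pi_i^{-1}(\p)}[Z(Q):\kappa(\p)]\le\ell .$$
In particular, every fibre of $\pi_i$ has at most $\ell$ points.

\pf In Steps 1 and 2 we construct a stratum whose least element is a given prime $P$. In Step 3 we assemble the strata.

\st{Step 1} Put $A=R/P$ and $H=Z(P)$. By Lemma 3.1, Section 2 applies with $L=H$. The algebra $B=AH$ is the $H$-point attached to $(P,\mathrm{id})$. By Proposition 2.6 there is a nonzero $k$-small $T\in\Lambda(B)$. By Lemma 2.8, 2) there is $a\in A$ such that $b=Ta\in B$ is nonzero.

Choose $D_1,\ldots,D_t\in\DT_k$ such that the classes $[TD_i\Theta]$ form a basis of $K\DT_k[T\Theta]$. Here $t<\binom{k+2n+1}{2n+1}$. For each $D$ in a basis of $\DT_k$, clearing denominators gives identities
$$g\,TD\Theta=\sum_{i=1}^tg_i\,TD_i\Theta+\sum_j\rho_jE_j\Theta,\qquad\Psi(w)\rho_j=0,\eqno(3.1)$$
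where $g,g_i\in H[w]$, $g\ne0$, $E_j\in\DT$ and $\rho_j\in\Lambda(B)[w]$. We may take the same $g$ for all $D$.

Lift $T$ to $H\otimes R\otimes R^{\op}$ and the $\rho_j$ to $(H\otimes R\otimes R^{\op})[w]$. These lifts and the polynomials $g,g_i$ involve only finitely many elements of $H$. Let $Z\subset H$ be a finitely generated subalgebra which contains these elements, the inverse of one nonzero coefficient of $g$, and a set of generators of the field $H$. Then $b\in AZ$, and all terms of (3.1) are series with coefficients in $AZ$.

Let $Z\to L$ be any $F$-homomorphism to a finitely generated field extension of $F$. The algebra $B_L=L\otimes_ZAZ$ is a factor of $L\otimes R$. Apply the homomorphism $AZ\to B_L$ to (3.1). The polynomial $g$ remains nonzero, and the images of the $\rho_j$ belong to the right ideal $J$ of $B_L$. Hence \emph{the image of $T$ in $\Lambda(B_L)$ is $k$-small}.

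\st{Step 2} Choose $m$ with $I_Z^mb\subset I_Z$ and put $I=I_Z^mbA$. This is a nonzero ideal of $A$ contained in $I_Z$. Let $X$ be the set of primes of $A$ which do not contain $I$. For $Q\in X$ the map $f_Q$ is defined, and $f_Q(b)\ne0$ because $f_Q(I)\ne0$.

Fix $\p\in\Spec Z$ and a finitely generated extension $L$ of $\kappa(\p)$. Consider a pair $(Q,\iota)$, where $Q\in X$, $\pi(Q)=\p$, and $\iota:Z(Q)\to L$ is an embedding over $\kappa(\p)$. The homomorphism
$$1\otimes f_Q:\ B_L=L\otimes_ZAZ\longrightarrow L\otimes_{Z(Q)}\Fract(A/Q)$$
maps $B_L$ onto the $L$-point attached to $(Q,\iota)$. The element $T$ does not vanish at this point, since it sends the image of $a$ to $1\otimes f_Q(b)\ne0$. Distinct pairs give distinct $L$-points. By Step 1 and Proposition 2.10 there are at most $\ell=\ell(n,k)$ such pairs, whatever $\p$ and $L$ are.

Let $\Omega\supset\kappa(\p)$ be an algebraically closed field of infinite transcendence degree. By Lemma 3.1, any finitely many embeddings $Z(Q)\to\Omega$ take values in one finitely generated subfield. So there are at most $\ell$ pairs $(Q,\iota)$ as above with $\iota:Z(Q)\to\Omega$. A finitely generated transcendental extension of $\kappa(\p)$ has infinitely many embeddings in $\Omega$. A finite extension has as many embeddings as its degree. This proves the inequality 3) for $X$.

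\st{Step 3} Let $Y$ be a nonempty closed subset of $\Spec R$. Let $P$ be one of its finitely many minimal elements, and $P'$ the intersection of the others ($P'=R$ if there are none). Let $I\supsetneq P$ now denote the preimage in $R$ of the ideal of Step 2. The set
$$\{Q\in Y:\ Q\not\supset IP'\}=\{Q:\ Q\supset P,\ Q\not\supset P+IP'\}$$
is open in $Y$, contains $P$, and lies in the set $X$ of Step 2. Take it as a stratum and repeat the construction for its complement in $Y$. We start from $Y=\Spec R$. The process stops because $\Spec R$ is a Noetherian space. Let $\ell$ be the largest of the bounds which occur. $\Box$

\medskip
Recall that $R$ satisfies the Nullstellensatz if its primes are intersections of primitive ideals and the endomorphism rings of its simple modules are algebraic over $F$. In that case locally closed primes are primitive, and primitive ideals are rational. The Nullstellensatz holds for every finitely generated Noetherian algebra over an uncountable field ([BG], II.7).

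\st{Corollary 3.4} Let $R$ obey A1--A3. Then every rational ideal of $R$ is locally closed in $\Spec R$. If $R$ satisfies the Nullstellensatz, for example if $F$ is uncountable, then the following are equivalent for $Q\in X_i$:\\
1) $Q$ is primitive;\\
2) $Q$ is rational;\\
3) $Q$ is locally closed;\\
4) $\pi_i(Q)$ is a maximal ideal of $Z_i$.
\pf By Theorem 3.3, $Z(Q)$ is a finite extension of $\kappa(\pi_i(Q))$. So 2) and 4) are equivalent. If they hold, the fibre through $Q$ is finite and closed in $X_i$. Every point of a finite set of prime ideals is locally closed in that set. As $X_i$ is locally closed, 3) follows. The Nullstellensatz gives 3)$\Rightarrow$1)$\Rightarrow$2). $\Box$

\medskip
For Example 1 this reproves the theorem of Dixmier and Moeglin in the case of algebraic Lie algebras. It uses only the PBW theorem and the existence of a basis of nilpotent and integral semisimple elements.

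\st{Corollary 3.5} If $R$ obeys A1--A3 and all its prime ideals are rational, then $\Spec R$ is finite.
\pf Each $P_i$ is rational, so $Z_i$ is a field and $X_i$ is a single fibre. $\Box$

\medskip
Many multiparameter algebras, such as multiparameter quantum matrices, are twists of one-parameter ones. Let $R$ be graded by $\Z^r$ and let $\chi$ be a bicharacter of $\Z^r$ with values in $F^*$. The twist $R^\chi$ is the space $R$ with the product $a*b=\chi(\deg a,\deg b)ab$.

\st{Corollary 3.6} Let $F$ be algebraically closed and let $R$ be a $\Z^r$-graded algebra obeying A1--A3. Then every rational ideal of $R^\chi$ is locally closed.
\pf The torus $G=(F^*)^r$ acts rationally on both algebras. Write $P{:}G$ for the largest $G$-stable ideal in $P$. A $G$-prime ideal is called $G$-rational if the $G$-invariants of the extended centroid of its factor algebra are just $F$. We use two results stated in the Introduction of [Lo]. First, $P\mapsto P{:}G$ maps the rational ideals onto the $G$-rational ideals. Second (Theorem 1 there), a rational $P$ is locally closed if and only if $P{:}G$ is locally closed among the $G$-prime ideals.

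The algebras $R$ and $R^\chi$ have the same graded ideals, with the same products. Hence they have the same space of $G$-prime ideals. An invariant element of the extended centroid of a $G$-prime factor is represented by a bimodule map of degree zero defined on a nonzero graded ideal. Such maps are the same for the two multiplications. So the $G$-rational ideals coincide as well. They are locally closed by Corollary 3.4 for $R$, and the statement follows. $\Box$

\st{Example 3.7} One cannot take $\ell=1$ in Theorem 3.3. Let $R=U(\mathfrak{sl}_2(\C))$ and consider the stratum of the zero ideal. Its algebra $Z_i$ consists of rational functions of the Casimir element, and every nonzero ideal of $R$ contains a nonzero polynomial in this element. So, for almost all $m$, the annihilator of the simple module of dimension $m$ and the minimal primitive ideal below it lie in this stratum and in one fibre.

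\st{Example 3.8} It is not enough that elements of rank one generate the algebra. By [BLLM], Theorem 9.1, there is a differential operator ring $A$ over an affine commutative complex algebra which obeys A1 and A2 but not the Dixmier--Moeglin equivalence. The same is then true of the algebra of $2\times2$ matrices over $A$. This algebra is generated by finitely many elements $ae_{12}$ and by $e_{21}$. They have square zero, so they are of type (a).

\st{Example 3.9} It is not enough that the generators in Lemma 1.4 have finite and diagonalizable adjoint action. Let $p,q\in\C^*$ be multiplicatively independent. Let $R$ be the generalized Weyl algebra [Ba] generated by commuting $s,t$ and by $x,y$, with the relations
$$xs=psx,\quad xt=qtx,\quad sy=pys,\quad ty=qyt,$$
$$yx=1+s+t,\qquad xy=1+ps+qt .$$
It satisfies the weight condition of Lemma 1.4 with all weights $1$. It embeds in the algebra of twisted Laurent polynomials in $s,t,x$ and has the same skew field of fractions, whose center is $\C$. So the zero ideal is rational. All four generators have finite and diagonalizable adjoint action, but for $x$ and $y$ the eigenvalues generate the group $\langle p,q\rangle$ of rank two.

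For $m\ge1$ the equations $1+s+t=0$ and $1+p^ms+q^mt=0$ have a solution $(s_m,t_m)$ with $s_mt_m\ne0$. Define a module with basis $v_0,\ldots,v_{m-1}$ by
$$sv_j=p^js_mv_j,\quad tv_j=q^jt_mv_j,\quad yv_j=v_{j+1},\quad xv_j=(1+p^js_m+q^jt_m)v_{j-1},$$
where $v_{-1}=v_m=0$.

Every nonzero ideal of $R$ contains a nonzero $f\in\C[s,t]$. Indeed, grade $R$ by $\deg x=1$, $\deg y=-1$. The operators $l_s-p^jr_s$ produce a nonzero homogeneous element of the ideal, and we multiply it by a power of $x$ or $y$. If the zero ideal were locally closed, some such $f$ would lie in all nonzero primes. It would then kill the composition factors of all the above modules, so $f(p^js_m,q^jt_m)=0$ for $0\le j<m$. The numbers $p^aq^b$ are distinct. Taking $m$ equal to the number of monomials of $f$, we get $f=0$ by the Vandermonde determinant. Thus the zero ideal is rational and not locally closed.

\end{document}
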